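\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Long-Range Order for the Spin-$\frac12$ XY Model\\ on the Honeycomb Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reflection positivity yields ground state long-range order for the quantum XY model of any spin on the square lattice. On the honeycomb lattice, where each site has only three neighbors, the case of spin $\frac12$ has remained open. In this article we settle it. In every infinite volume limit of the ground states on hexagonal tori, the planar two-point function tends to a positive constant, for which we give an explicit lower bound. Equivalently, hard-core bosons at half filling on the honeycomb lattice have off-diagonal long-range order. We prove gaussian domination for the energy density, derive an infrared bound from it by a weak measurement, and combine this bound with the correlation inequalities of the XY model. The proof needs no computer assistance.
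\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Reflection positivity is the classical route to the breaking of continuous symmetries in lattice systems. Fr\"ohlich, Simon and Spencer~\cite{FSS76} introduced infrared bounds for classical spins, Dyson, Lieb and Simon~\cite{DLS78} established them for quantum spins, and Neves and Perez~\cite{NP86} observed that they produce ordered ground states already in two dimensions; see~\cite{BU22} for a survey. At zero temperature there is no small parameter. The method ends in a numerical inequality, which becomes harder to satisfy as the spin and the coordination number decrease.

We are concerned with the \emph{quantum XY model}
\begin{gather*}
H=-\sum_{\{x,y\}}\big(S^1_xS^1_y+S^2_xS^2_y\big),
\end{gather*}
where the sum runs over the edges of a lattice. For spin $S=\frac12$ it is the gas of hard-core lattice bosons~\cite{MM56}, and planar order means Bose--Einstein condensation. Kennedy, Lieb and Shastry~\cite{KLS88b} and Kubo and Kishi~\cite{KK88} proved in 1988 that its ground state is ordered on the square lattice for every spin. For the spin-$\frac12$ Heisenberg antiferromagnet on that lattice, a bootstrap proof of N\'eel order has recently been given by Chadha, Wang, Nosov, Scheer and Khalaf~\cite{CWNSK26}.

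Less is known on the honeycomb lattice. Infrared bounds were applied there by Affleck, Kennedy, Lieb and Tasaki~\cite{AKLT88} to the Heisenberg antiferromagnet with $S\ge\frac32$; see~\cite{ONT89} for anisotropic interactions. The work closest to ours is that of Wojtkiewicz, Wohlfeld and Ole\'s~\cite{WWO22}, which treats the XY model for $S\ge2$. To our knowledge, no earlier result gives planar order on this lattice for $S=\frac12$. This is the case of bosons with one particle per unit cell, so the filling alone does not exclude an insulating ground state.

Our main result, Theorem~\ref{thm:main}, states that for $S=\frac12$ every infinite volume limit $\omega$ of the ground states on hexagonal tori satisfies
\begin{gather*}
\lim_{|x-y|\to\infty}\omega\big(S^1_xS^1_y\big)>\frac3{400}.
\end{gather*}
In the language of bosons, the condensate fraction exceeds three percent. We include the much easier case $S\ge1$, so that the theorem covers all spins, but the new case is $S=\frac12$.

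There are two obstacles. The first is geometric. As Frank and Lieb~\cite{FL11} point out, periodic boundary conditions for the honeycomb lattice can be adapted to only one of its three families of reflections at a time. We follow them in working with the energy per site, which does not depend on the boundary condition. This gives gaussian domination only up to a boundary term, and such a term destroys the usual passage to the infrared bound through second order perturbation theory. We replace that step by a variational argument. All spins are measured weakly, and the external field is chosen as a function of the outcome. Both the cost of the measurement and the gain from the field are then proportional to the volume, so the boundary term can be neglected.

The second obstacle is numerical: the criterion of~\cite{KLS88b} fails on this lattice for $S=\frac12$ (Remark~\ref{rem:KLS}). We overcome this with the Griffiths--Ginibre inequalities for the XY model, which go back to Gallavotti~\cite{Ga71} and which we use in the form due to Benassi, Lees and Ueltschi~\cite{BLU16}. One of them provides a lower bound for a further moment of the structure factor. The other reduces the numerator of the infrared bound.

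The article is arranged as follows. Section~\ref{sec:model} introduces the model and its ground states. In Section~\ref{sec:RP} we prove gaussian domination for the energy density (Theorem~\ref{thm:GD}), and in Section~\ref{sec:IR} we deduce the infrared bound (Theorem~\ref{thm:IR}). Section~\ref{sec:LRO} contains the main theorem and its consequence for the spontaneous magnetization. Two lattice integrals are estimated in the appendix.

\section{The XY model on the honeycomb lattice}\label{sec:model}

This section fixes the notation for the lattice, the Hamiltonians and the states.

Consider the tiling of $\R^2$ by equilateral triangles of side $1$. Its lines are called \emph{walls}, and they have three directions $i=1,2,3$. The \emph{honeycomb lattice} $\bH$ is the graph whose vertices are the centers of the triangles, two of them being adjacent if the triangles share a side. An edge is \emph{of type~$i$} if it crosses a wall of direction~$i$, so every vertex lies on one edge of each type. The reflection in a wall is an automorphism of~$\bH$ which exchanges the endpoints of every edge crossing that wall. We write $\Gamma\cong\Z^2$ for the translation group of the tiling. It has two orbits of vertices and three orbits of edges.

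Fix $S\in\{\frac12,1,\frac32,\dots\}$ and let $S^1,S^2,S^3$ be the spin operators on $\C^{2S+1}$, with $[S^1,S^2]=iS^3$ and its cyclic permutations. We use an orthonormal basis in which $S^1$ is diagonal and $S^2$ is real.

\begin{Definition}
(a) For a finite graph $\Lambda$, a function $h\colon\Lambda\to\R$ and an edge $\{x,y\}$, we put
\begin{gather*}
\Phi_{xy}(h):=-S^1_xS^1_y-S^2_xS^2_y-\big(S^1_x-S^1_y\big)(h_x-h_y)+\tfrac12(h_x-h_y)^2 .
\end{gather*}
We write $H_\Lambda(h)$ for the sum of these operators over the edges of $\Lambda$, and $E_\Lambda(h)$ for its lowest eigenvalue. The XY Hamiltonian is $H_\Lambda(0)$.

(b) A function $h\colon\bH\to\R$ is \emph{periodic} if it is invariant under a subgroup $\Gamma'\subseteq\Gamma$ of finite index. Its \emph{energy density} is
\begin{gather*}
e(h):=\lim_{L\to\infty}\frac{E_{\bH/L\Gamma'}(h)}{|\bH/L\Gamma'|}.
\end{gather*}
\end{Definition}

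By the usual subadditivity argument, this limit exists and equals the limit for free boundary conditions. In particular it does not depend on $\Gamma'$. We shall use the estimates
\begin{gather}\label{eq:edge}
\|\Phi_{xy}(0)\|\le2S^2,\qquad
\Phi_{xy}(h)\ge\Phi_{xy}(0)-\tfrac12\big(S^1_x-S^1_y\big)^2\ge\Phi_{xy}(0)-2S^2 .
\end{gather}

\begin{Definition}
Let $\omega_L$ be the limit as $\beta\to\infty$ of the Gibbs states of $H_\Lambda(0)$ on the hexagonal torus $\Lambda=\bH/L\Gamma$. A \emph{limit ground state} is a state $\omega$ on the quasi-local algebra of~$\bH$ such that $\omega_L\to\omega$ on all local observables along some sequence $L\to\infty$.
\end{Definition}

Limit ground states exist by compactness. They are invariant under the symmetries of the tiling, which act transitively on the edges, and under the spin rotations that preserve the third axis. Hence the numbers
\begin{gather}\label{eq:K}
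K:=\omega\big(S^1_xS^1_y\big)=\omega\big(S^2_xS^2_y\big),\qquad K':=-\omega\big(S^3_xS^3_y\big)
\end{gather}
do not depend on the edge $\{x,y\}$. There are $\frac32$ edges per vertex, and the product state with $S^1_x=S$ for all $x$ has energy $-S^2$ per edge. Therefore
\begin{gather}\label{eq:e0}
e(0)=-3K\qquad\text{and}\qquad K\ge S^2/2 .
\end{gather}

\section{Gaussian domination for the energy density}\label{sec:RP}

The aim of this section is the inequality $e(h)\ge e(0)$. We first treat one family of parallel walls, on tori adapted to that family, and then combine the three families.

\subsection{Reflections in parallel walls}

We need the ground state form of reflection positivity from~\cite{KLS88a}, and we include its short proof.

\begin{Lemma}\label{lem:RP}
For tuples $X=(A,C_1,\dots,C_N)$ and $X'=(A',C'_1,\dots,C'_N)$ of real symmetric matrices of the same size, let $\lambda(X,X')$ be the lowest eigenvalue of $A\otimes1+1\otimes A'-\sum_lC_l\otimes C'_l$. Then
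\begin{gather*}
\lambda(X,X')\ge\tfrac12\big(\lambda(X,X)+\lambda(X',X')\big).
\end{gather*}
\end{Lemma}

\begin{proof}
Take a real unit eigenvector for $\lambda(X,X')$, with Schmidt decomposition $\sum_at_a\,u_a\otimes u'_a$, where $t_a\ge0$ and $(u_a)$, $(u'_a)$ are real orthonormal bases. We write unprimed matrices in the first basis and primed matrices in the second. Then
\begin{gather*}
\lambda(X,X')=\sum_at_a^2\,(A_{aa}+A'_{aa})-\sum_{l,a,b}t_at_b\,(C_l)_{ab}(C'_l)_{ab}.
\end{gather*}
Since $cc'\le\frac12(c^2+c'^2)$, this is at least the mean of the energy of $\sum_at_a\,u_a\otimes u_a$ for the pair $(X,X)$ and the energy of $\sum_at_a\,u'_a\otimes u'_a$ for the pair $(X',X')$.
\end{proof}

Fix a direction $i$. The walls of this direction cut the plane into strips, which we number by $j\in\Z$. The vertices in the $j$th strip form a doubly infinite path $Z_j$ whose edges alternate between the two types different from~$i$. Consecutive paths are joined by the edges of type~$i$.

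Let $h$ be periodic. We write $h^{[j]}$ for the function which agrees with $h$ on $Z_j$ and is invariant under the reflections in all walls of direction~$i$. Choose non-zero periods $u,v\in\Gamma$ of $h$ such that $u$ is parallel to these walls, while $v$ is perpendicular to them and shifts the strips by an even number~$2p$. Then $u$ and $v$ are also periods of every $h^{[j]}$, and $h^{[j+2p]}=h^{[j]}$.

\begin{Lemma}\label{lem:chess}
$e(h)\ge\frac1{2p}\sum_{j=1}^{2p}e\big(h^{[j]}\big)$.
\end{Lemma}

\begin{proof}
This is a chessboard estimate in the sense of~\cite{FILS78}. For large $L$, let $\Lambda:=\bH/L(\Z u+\Z v)$ and $q:=Lp$. Then $\Lambda$ consists of $2q$ rings, the images of the $Z_j$. We identify consecutive rings by the reflection in the wall between them. This is consistent, because the product of $2q$ consecutive reflections is the translation by~$Lv$. A function on $\Lambda$ thus becomes a cyclic sequence $g=(g_j)_{j\in\Z/2q\Z}$ of functions on a single ring. If $h$ corresponds to $(h_j)$, then $h^{[j]}$ corresponds to the constant sequence $(h_j,\dots,h_j)$.

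Each wall of direction $i$, together with the opposite wall of the torus, divides $\Lambda$ into two halves of $q$ rings. The reflection exchanges the halves, and every edge between them joins a vertex $x$ to its mirror image~$y$. For such an edge, write $g(x)$ and $g(y)$ for the values of $g$. Then
\begin{gather*}
\Phi_{xy}(g)=\sum_{z\in\{x,y\}}\big(\tfrac12g(z)^2-g(z)S^1_z\big)
-\big(S^1_x-g(x)\big)\big(S^1_y-g(y)\big)-S^2_xS^2_y .
\end{gather*}
All matrices that occur are real and symmetric. Hence Lemma~\ref{lem:RP} gives
\begin{gather}\label{eq:refl}
E_\Lambda(g)\ge\tfrac12\big(E_\Lambda(g^+)+E_\Lambda(g^-)\big),
\end{gather}
where $g^\pm$ are the two reflection symmetric functions that agree with $g$ on one of the halves.

On the finite set of cyclic sequences with entries in $\{h_1,\dots,h_{2q}\}$, consider
\begin{gather*}
F(g):=E_\Lambda(g)-\frac1{2q}\sum_jE_\Lambda(g_j,\dots,g_j).
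\end{gather*}
This function also satisfies~\eqref{eq:refl}. If $g$ minimizes $F$, then so do $g^+$ and $g^-$. Choose a minimizer with a run of equal consecutive entries of the greatest possible length~$\ell$. Reflecting at one end of this run gives a minimizer with a run of length at least $2\min(\ell,q)$. It follows that $\ell=2q$. As $F$ vanishes on constant sequences, $F\ge0$. We apply this to $h$, divide by $|\Lambda|$ and let $L\to\infty$.
\end{proof}

\subsection{Combining the three directions}

The passage from $h$ to $h^{[j]}$ removes the gradient on all edges of type~$i$. Reflections in a second direction bring some of it back, because they permute the types. However, the proportion of edges with non-zero gradient decreases by a fixed factor in each step, and this suffices.

\begin{Theorem}[Gaussian domination]\label{thm:GD}
Every periodic function $h\colon\bH\to\R$ satisfies $e(h)\ge e(0)$.
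\end{Theorem}

\begin{proof}
Let $d_i(h)\in[0,1]$ be the proportion of the edges $\{x,y\}$ of type $i$ with $h_x\ne h_y$, and put $d:=d_1+d_2+d_3$. Let $c\ge0$ be the least constant such that
\begin{gather*}
e(h)\ge e(0)-c\,d(h)\qquad\text{for all periodic } h.
\end{gather*}
By~\eqref{eq:edge}, such a constant exists and $c\le S^2$.

Given $h$, choose the direction $i$ so that $d_i(h)\ge d(h)/3$. The function $h^{[j]}$ has no gradient on edges of type~$i$, and its restriction to each path $Z_{j'}$ is a copy of $h|_{Z_j}$. Thus $d(h^{[j]})$ is twice the proportion of the edges of $Z_j$ on which $h$ has non-zero gradient. Averaging over $j$, we get
\begin{gather*}
\frac1{2p}\sum_{j=1}^{2p}d\big(h^{[j]}\big)=d(h)-d_i(h)\le\tfrac23\,d(h).
\end{gather*}
Lemma~\ref{lem:chess} now yields $e(h)\ge e(0)-\frac23c\,d(h)$. Therefore $c\le\frac23c$, and so $c=0$.
\end{proof}

Let $T_n\subseteq\bH$ be the induced subgraph on the $n^2$ vertices inside a triangle of side $n$ bounded by walls. In the next statement it is essential that the error does not depend on~$h$.

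\begin{Corollary}\label{cor:GD}
For every $n\ge1$ and every $h\colon T_n\to\R$,
\begin{gather*}
H_{T_n}(h)\ge n^2e(0)-3S^2n .
\end{gather*}
\end{Corollary}

\begin{proof}
Repeated reflection in the sides of the large triangle tiles the plane and extends $h$ to a periodic function $\tilde h$. Each copy of $T_n$ is joined to its neighbors by $3n$ edges, each shared by two copies, and on these edges $\tilde h$ has no gradient. We use the product of ground states of the copies as a trial state. By Theorem~\ref{thm:GD} and~\eqref{eq:edge},
\begin{gather*}
n^2e(0)\le n^2e\big(\tilde h\big)\le E_{T_n}(h)+\tfrac{3n}2\cdot2S^2 .\qedhere
\end{gather*}
\end{proof}

\section{The infrared bound in infinite volume}\label{sec:IR}

In this section $\omega$ is a limit ground state, and we turn Corollary~\ref{cor:GD} into a bound on the Fourier transform of the kernel $G_{xy}:=\omega(S^1_xS^1_y)$.

\subsection{Spectral measures}

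We label the vertices by $(a,\alpha)\in\Z^2\times\{1,2\}$, so that $\Gamma$ acts on the first factor and $(a,1)$ is adjacent to $(a,2)$, $(a+(1,0),2)$ and $(a+(0,1),2)$. For a $\Gamma$-invariant kernel $X$ on $\bH$, let $\tau(X):=\frac12\sum_\alpha X_{(0,\alpha),(0,\alpha)}$ be its trace per site. If $X$ has finite range, its symbol is the $2\times2$ matrix
\begin{gather*}
\widehat X(k)_{\alpha\beta}:=\sum_aX_{(0,\alpha),(a,\beta)}\,e^{ik\cdot a},\qquad k\in\T^2=(\R/2\pi\Z)^2 .
\end{gather*}
The transition kernel $P$ of the simple random walk on $\bH$ has the symbol
\begin{gather*}
\widehat P(k)=\begin{pmatrix}0&\varphi(k)\\ \overline{\varphi(k)}&0\end{pmatrix},
\qquad\varphi(k)=\tfrac13\big(1+e^{ik_1}+e^{ik_2}\big).
\end{gather*}
The kernel $G$ is real, $\Gamma$-invariant and positive semidefinite. By Bochner's theorem, there is a measure $\widehat G$ on $\T^2$, with values in the positive semidefinite $2\times2$ matrices, such that $G_{(0,\alpha),(a,\beta)}=\int e^{-ik\cdot a}\,d\widehat G_{\alpha\beta}(k)$.

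\begin{Definition}
On the compact set $\Sigma:=\{(k,\gamma)\in\T^2\times[-1,1]\colon\gamma=\pm|\varphi(k)|\}$ we define positive measures $\nu$ and $\mu$ by
\begin{gather*}
\int f\,d\nu:=\frac12\int_{\T^2}\tr f\big(k,\widehat P(k)\big)\,\frac{dk}{(2\pi)^2},\qquad
\int f\,d\mu:=\frac12\int_{\T^2}\tr\big(f\big(k,\widehat P(k)\big)\,d\widehat G(k)\big)
\end{gather*}
for $f\in C(\Sigma)$.
\end{Definition}

The measure $\nu$ has full support and no atoms, and it is invariant under $\gamma\mapsto-\gamma$. Both measures are invariant under $k\mapsto-k$, because $P$ and $G$ are real. We call a function on $\Sigma$ \emph{even} if it is invariant under $k\mapsto-k$. The only point of $\Sigma$ with $\gamma=1$ is $o:=(0,1)$.

Let $\cA$ be the real algebra generated by $P$ and the operators $U_a+U_{-a}$, where $U_a$ is the translation by $a\in\Z^2$. It consists of commuting real symmetric kernels of finite range. Each $B\in\cA$ has a symbol of the form $b(k,\widehat P(k))$, where $b(k,\gamma)$ is a real polynomial in $\gamma$ and the functions $\cos(k\cdot a)$, and
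\begin{gather}\label{eq:traces}
\tau(B)=\int b\,d\nu,\qquad\tau(BG)=\int b\,d\mu .
\end{gather}
By the Stone--Weierstrass theorem, these polynomials are dense in the real even continuous functions on~$\Sigma$.

\subsection{Weak measurement of the spins}

\begin{Proposition}\label{prop:meas}
All real even functions $b,r\in C(\Sigma)$ satisfy
\begin{gather}\label{eq:quad}
\int(1-\gamma)\,rb\,d\mu\le\int\Big(\tfrac18(K+K'\gamma)\,b^2+\tfrac12(1-\gamma)\,r^2\Big)d\nu .
\end{gather}
\end{Proposition}

\begin{proof}
By density we may assume that $b$ and $r$ correspond to kernels $B,R\in\cA$. Let $B_n,R_n$ be their restrictions to $T_n\times T_n$, and let $s=(S^1_x)_{x\in T_n}$, a vector of commuting diagonal operators. For $\eta\in\R^{T_n}$ we put
\begin{gather*}
M(\eta):=(2\pi)^{-n^2/4}\exp\big(-\tfrac14|\eta-B_ns|^2\big).
\end{gather*}
For each value of $s$, the function $M(\eta)^2$ is the gaussian probability density with mean $B_ns$ and covariance~$1$. We apply Corollary~\ref{cor:GD} with $h=R_n\eta$, multiply by $M(\eta)$ on both sides, and integrate:
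\begin{gather}\label{eq:sandwich}
\int M(\eta)\,H_{T_n}(R_n\eta)\,M(\eta)\,d\eta\ge n^2e(0)-3S^2n .
\end{gather}
If $\Delta_n\ge0$ denotes the graph Laplacian of $T_n$, then
\begin{gather*}
H_{T_n}(h)=H_{T_n}(0)-\la s,\Delta_nh\ra+\tfrac12\la h,\Delta_nh\ra .
\end{gather*}

The last two terms commute with $M(\eta)$. Their contribution to~\eqref{eq:sandwich} is
\begin{gather*}
-\la s,\Delta_nR_nB_ns\ra+\tfrac12\la R_nB_ns,\Delta_nR_nB_ns\ra+\tfrac12\tr(R_n\Delta_nR_n).
\end{gather*}
Away from the boundary, $\Delta_n$ agrees with $3(1-P)$. The kernels $B$ and $R$ have finite range, and $G$ is bounded. If we apply $\omega$, divide by $n^2$ and let $n\to\infty$, then by~\eqref{eq:traces} this contribution tends to
\begin{gather*}
I_1(b,r):=-3\int(1-\gamma)\,rb\,d\mu+\frac32\int(1-\gamma)\,r^2b^2\,d\mu+\frac32\int(1-\gamma)\,r^2\,d\nu .
\end{gather*}

We turn to $H_{T_n}(0)$. The map $X\mapsto\int M(\eta)XM(\eta)\,d\eta$ multiplies the matrix element of $X$ between two configurations $s',s''$ by $\exp(-\frac18|B_n(s'-s'')|^2)$. In particular it fixes $S^1_xS^1_y$. Further,
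\begin{gather*}
S^2_xS^2_y=Q^+_{xy}+Q^-_{xy},\qquad Q^\pm_{xy}:=\tfrac12\big(S^2_xS^2_y\mp S^3_xS^3_y\big).
\end{gather*}
The operators $V:=S^2+iS^3$ and $V^*$ raise and lower $S^1$ by one, and we have $4Q^+_{xy}=V_xV_y+V_x^*V_y^*$ and $4Q^-_{xy}=V_xV_y^*+V_x^*V_y$. So $Q^\pm_{xy}$ changes the configuration by $\delta_x\pm\delta_y$ or by its negative. Consequently
\begin{gather*}
\int M(\eta)H_{T_n}(0)M(\eta)\,d\eta
=H_{T_n}(0)+\sum_{\{x,y\}}\sum_\pm\Big(1-e^{-\frac18|B_n(\delta_x\pm\delta_y)|^2}\Big)Q^\pm_{xy}.
\end{gather*}
By~\eqref{eq:K} and~\eqref{eq:e0}, $\omega(Q^\pm_{xy})=\frac12(K\pm K')$ and $n^{-2}\omega(H_{T_n}(0))\to e(0)$. The expectation of the last display, divided by $n^2$, therefore tends to $e(0)+I_2(b)$, where
\begin{gather*}
I_2(b):=\frac14\sum_{y\sim x}\sum_\pm(K\pm K')\Big(1-e^{-\frac18|B(\delta_x\pm\delta_y)|^2}\Big).
\end{gather*}
Here $x$ is a fixed vertex, whose three edges represent the three orbits of edges.

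We conclude from~\eqref{eq:sandwich} that $I_1(b,r)+I_2(b)\ge0$. Now we replace $(b,r)$ by $(\eps b,\eps r)$, divide by $\eps^2$ and let $\eps\to0$. The middle term of $I_1$ disappears, and
\begin{align*}
\lim_{\eps\to0}\eps^{-2}I_2(\eps b)
&=\frac1{16}\sum_{y\sim x}\Big(K\big((B^2)_{xx}+(B^2)_{yy}\big)+2K'(B^2)_{xy}\Big)\\
&=\frac38\big(K\tau(B^2)+K'\tau(PB^2)\big)=\frac38\int(K+K'\gamma)\,b^2\,d\nu .
\end{align*}
Dividing the resulting inequality by $3$ gives~\eqref{eq:quad}.
\end{proof}

\begin{Theorem}[Infrared bound]\label{thm:IR}
For every limit ground state we have $|K'|\le K$, and there exist a number $m\ge0$ and a function $g\in L^1(\nu)$ such that
\begin{gather}\label{eq:IR}
\mu=m\,\delta_o+g\,\nu,\qquad0\le g(k,\gamma)\le\frac12\sqrt{\frac{K+K'\gamma}{1-\gamma}} .
\end{gather}
Moreover, $\omega(S^1_xS^1_y)\to m$ as $|x-y|\to\infty$.
\end{Theorem}

\begin{proof}
Taking $r=0$ in~\eqref{eq:quad} shows that $K+K'\gamma\ge0$ on $\Sigma$, that is, $|K'|\le K$. Let $f\in C(\Sigma)$ be even and non-negative, and let $\eps>0$. We apply~\eqref{eq:quad} with
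\begin{gather*}
b=\sqrt{ft},\qquad r=\sqrt{f/t},\qquad t:=2\sqrt{\frac{1-\gamma+\eps}{K+K'\gamma+\eps}} .
\end{gather*}
The integrand on the right is then at most $\frac12f\sqrt{(K+K'\gamma+\eps)(1-\gamma+\eps)}$. We let $\eps\to0$. As both measures are invariant under $k\mapsto-k$, we obtain
\begin{gather*}
(1-\gamma)\,\mu\le\tfrac12\sqrt{(K+K'\gamma)(1-\gamma)}\;\nu .
\end{gather*}
This is~\eqref{eq:IR}, with $m:=\mu(\{o\})$.

The image of $\mu$ in $\T^2$ is $\frac12\tr\widehat G$, and the image of $\nu$ is the Haar measure. So $\tr\widehat G$ is the sum of $2m\delta_0$ and an absolutely continuous measure. Since $\widehat G$ is positive semidefinite, all its entries are absolutely continuous away from~$0$. The measure $\mu$ has no atom at $(0,-1)$, so the matrix $\widehat G(\{0\})$ annihilates the eigenvector $(1,-1)$ of $\widehat P(0)$. This matrix is hermitian with trace $2m$, hence all its entries equal~$m$. The last assertion now follows from the Riemann--Lebesgue lemma.
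\end{proof}

\section{Long-range order}\label{sec:LRO}

It remains to show that the atom in~\eqref{eq:IR} is present. For this we estimate $\int(1+\gamma)^2\,d\mu$ from both sides. The upper estimate involves the lattice integrals
\begin{gather}\label{eq:J}
J_0:=\int\frac{d\nu}{\sqrt{1-\gamma^2}}<1.52,\qquad J_1:=\int\frac{\gamma^2\,d\nu}{\sqrt{1-\gamma^2}}<0.73,
\end{gather}
whose bounds are proved in Appendix~\ref{app}.

\begin{Lemma}\label{lem:sum}
With $\rho:=K'/K\in[-1,1]$, we have
\begin{gather*}
4m\ge\int(1+\gamma)^2\,d\mu-\tfrac12\sqrt K\,\big(J_0+(2+\rho)J_1\big).
\end{gather*}
\end{Lemma}

\begin{proof}
For $|\gamma|<1$, the bound~\eqref{eq:IR} and the inequality of the arithmetic and geometric means give
\begin{gather*}
g\le\frac{\sqrt K}2\,\frac{\sqrt{(1+\rho\gamma)(1+\gamma)}}{\sqrt{1-\gamma^2}}
\le\frac{\sqrt K}2\,\frac{1+\frac12(1+\rho)\gamma}{\sqrt{1-\gamma^2}} .
\end{gather*}
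We multiply by $(1+\gamma)^2$ and integrate against $\nu$. Odd powers of $\gamma$ do not contribute, and the remaining part of $(1+\gamma)^2(1+\frac12(1+\rho)\gamma)$ is $1+(2+\rho)\gamma^2$. The atom at $o$ contributes $4m$ to $\int(1+\gamma)^2\,d\mu$.
\end{proof}

For $S=\frac12$ we write $\sigma^a_x:=2S^a_x$ for the Pauli matrices and $\sigma^a_A:=\prod_{x\in A}\sigma^a_x$. We use the following special case of the Griffiths--Ginibre inequalities.

\begin{Theorem}[{\cite[Theorem~1]{BLU16}}]\label{thm:Gin}
Let $S=\frac12$, let $\Lambda$ be a finite graph, and let $\la\cdot\ra$ be the Gibbs state of $H_\Lambda(0)$ at any inverse temperature $\beta>0$. Then, for all $A,B\subseteq\Lambda$,
\begin{gather*}
\la\sigma^1_A\sigma^1_B\ra\ge\la\sigma^1_A\ra\la\sigma^1_B\ra
\qquad\text{and}\qquad
\la\sigma^1_A\sigma^2_B\ra\le\la\sigma^1_A\ra\la\sigma^2_B\ra .
\end{gather*}
\end{Theorem}

The sets $A$ and $B$ need not be disjoint. Because of this, the second inequality also controls the third spin component, which does not occur in the Hamiltonian.

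\begin{Lemma}\label{lem:Gin}
Let $S=\frac12$ and $\kappa:=4K$. Then
\begin{gather*}
\rho\le\kappa\qquad\text{and}\qquad4\int(1+\gamma)^2\,d\mu\ge\tfrac43+2\kappa+\tfrac23\kappa^2 .
\end{gather*}
\end{Lemma}

\begin{proof}
The inequalities of Theorem~\ref{thm:Gin} pass to the limit state $\omega$. Let $A=B=\{x,y\}$ be an edge. From $\sigma^1\sigma^2=i\sigma^3$ we get $\sigma^1_A\sigma^2_A=-\sigma^3_x\sigma^3_y$. The second inequality thus reads $4K'\le\kappa^2$, which means $\rho\le\kappa$.

Next let $A=\{x,y\}$ and $B=\{y,z\}$ be two different edges. Then $\sigma^1_A\sigma^1_B=\sigma^1_x\sigma^1_z$, and the first inequality reads $4G_{xz}\ge\kappa^2$. The random walk is back at its starting point after two steps with probability~$\frac13$. Hence~\eqref{eq:traces} gives
\begin{gather*}
4\int d\mu=1,\qquad4\int\gamma\,d\mu=\kappa,\qquad4\int\gamma^2\,d\mu=4\tau(P^2G)\ge\tfrac13+\tfrac23\kappa^2,
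\end{gather*}
and the second assertion follows.
\end{proof}

\begin{Theorem}[Long-range order]\label{thm:main}
Let $\omega$ be a limit ground state of the XY model on the honeycomb lattice, with any spin $S\ge\frac12$. Then the limit
\begin{gather*}
m=\lim_{|x-y|\to\infty}\omega\big(S^1_xS^1_y\big)=\lim_{|x-y|\to\infty}\omega\big(S^2_xS^2_y\big)
\end{gather*}
exists and satisfies $m>\frac3{100}S^2$.
\end{Theorem}

\begin{proof}
The limit exists by Theorem~\ref{thm:IR}, and the two components agree by symmetry.

Let $S=\frac12$. Lemmas~\ref{lem:sum} and~\ref{lem:Gin}, together with~\eqref{eq:J}, show that
\begin{gather*}
16m\ge\tfrac43+2\kappa+\tfrac23\kappa^2-\sqrt\kappa\,(2.98+0.73\,\kappa).
\end{gather*}
From $(\sqrt\kappa-\frac34)^2\ge0$ we get $\sqrt\kappa\le\frac23\kappa+\frac38$. Inserting this and minimizing over $\kappa$, we find
\begin{gather*}
16m\ge\frac{259}{1200}-\frac{25}{96}\,\kappa+\frac9{50}\,\kappa^2
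\ge\frac{259}{1200}-\frac{25}{18}\Big(\frac{25}{96}\Big)^2>0.2158-0.0942>0.12 .
\end{gather*}
Thus $m>\frac3{400}=\frac3{100}S^2$.

Let $S\ge1$. Since $(1+\gamma)^2\ge4\gamma$, we have $\int(1+\gamma)^2\,d\mu\ge4K$. By~\eqref{eq:e0}, $K\ge S^2/2\ge\frac12$. Lemma~\ref{lem:sum} with $\rho\le1$ now gives
\begin{gather*}
4m\ge4K-1.855\sqrt K\ge\big(4-1.855\sqrt2\,\big)K>\tfrac23S^2 .\qedhere
\end{gather*}
\end{proof}

\begin{Remark}
For $S=\frac12$, the operators $a_x:=S^1_x-iS^2_x$ annihilate hard-core bosons. The invariance of $\omega$ under the spin rotation by $\pi$ about the first axis gives $\omega(a_x^*a_x)=\frac12$ and $\omega(a_x^*a_y)=2G_{xy}$ for $x\ne y$. Theorem~\ref{thm:main} therefore states that
\begin{gather*}
\lim_{|x-y|\to\infty}\omega(a_x^*a_y)=2m>\tfrac3{200},
\end{gather*}
so the condensate fraction $4m$ exceeds $0.03$.
\end{Remark}

The passage from long-range order to symmetry breaking is standard.

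\begin{Corollary}
For every $S\ge\frac12$ and $\lambda\in\R$, the ground state energy per site of $H-\lambda\sum_xS^1_x$ on the honeycomb lattice is at most $e(0)-0.24\,S|\lambda|$. In particular, the spontaneous magnetization is at least $0.24\,S$.
\end{Corollary}

\begin{proof}
We decompose a limit ground state $\omega$ into $\Gamma$-ergodic states \cite[Section~4.3]{BR87}. Every $\Gamma$-invariant state has XY energy at least $e(0)$ per site, and $\omega$ attains this value. Hence so does almost every component. Let $M_1$ and $M_2$ be the magnetizations per site of a component in the first two directions. In an ergodic state the variance of spatial averages tends to zero, so the mean of $M_1^2+M_2^2$ over the decomposition is $2m>0.06\,S^2$. Some component of minimal energy therefore has $M_1^2+M_2^2>(0.24\,S)^2$. We rotate it about the third axis until its magnetization points along the field, and use it as a trial state.
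\end{proof}

\begin{Remark}\label{rem:KLS}
(a) The argument of~\cite{KLS88b} uses only $\int\gamma\,d\mu=K$ and $K'\le K$. It proves $m>0$ if $2\sqrt K>\int_{\gamma>0}\gamma\sqrt{(1+\gamma)/(1-\gamma)}\,d\nu$. On the honeycomb lattice this integral is numerically about $0.85$, so $K$ would have to exceed about $0.18$. But for $S=\frac12$ the three edges at one vertex have lowest energy~$-1$, which forces $K\le\frac16$. This is why Lemma~\ref{lem:Gin} is needed.

(b) In Theorem~\ref{thm:main} the volume tends to infinity before the distance does. We make no claim about correlations in $\omega_L$ at distances comparable to~$L$, where the boundary term in Corollary~\ref{cor:GD} is too large. The proof also does not reach the spin-$\frac12$ Heisenberg antiferromagnet on the honeycomb lattice, to which Theorem~\ref{thm:Gin} does not apply.
\end{Remark}

\appendix

\section{Two lattice integrals}\label{app}

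Here we prove~\eqref{eq:J}. Let $p_n:=\int\gamma^{2n}\,d\nu$, so that $p_0=1$, $p_1=\frac13$ and $p_2=\frac5{27}$. The numbers
\begin{gather*}
w_n:=9^np_n=\int_{\T^2}\big|1+e^{ik_1}+e^{ik_2}\big|^{2n}\,\frac{dk}{(2\pi)^2}
\end{gather*}
are the even moments $1,3,15,93,639,\dots$ of the length of a planar walk with three uniformly distributed unit steps. They satisfy the recurrence~\cite{BNSW11}
\begin{gather}\label{eq:rec}
(n+1)^2w_{n+1}=\big(10n^2+10n+3\big)w_n-9n^2w_{n-1},\qquad n\ge1 .
\end{gather}

\begin{Lemma}\label{lem:pn}
For $n\ge1$ we have $p_n\le\dfrac{5}{12\,(n+\frac14)}$.
\end{Lemma}

\begin{proof}
Equality holds for $n=1$. It therefore suffices to show that $p_n/p_{n-1}\le(4n-3)/(4n+1)$ for $n\ge2$. For $n=2$ both sides equal~$\frac59$. If the inequality holds for some $n\ge2$, then~\eqref{eq:rec} gives
\begin{gather*}
\frac{p_{n+1}}{p_n}=\frac{10n^2+10n+3-n^2p_{n-1}/p_n}{9(n+1)^2}
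\le\frac{4n^3+n^2-2n-1}{(n+1)^2(4n-3)}\le\frac{4n+1}{4n+5}.
\end{gather*}
The last step follows from the identity
\begin{gather*}
(n+1)^2(4n-3)(4n+1)-\big(4n^3+n^2-2n-1\big)(4n+5)=2 .\qedhere
\end{gather*}
\end{proof}

\begin{Proposition}
$J_0<1.52$ and $J_1<0.73$.
\end{Proposition}

\begin{proof}
Write $(1-t)^{-1/2}=\sum_{n\ge0}c_nt^n$, where $c_0=1$ and all $c_n$ are positive. Then $J_0=\sum_nc_np_n$ and $J_1=\sum_nc_np_{n+1}$. For $a>0$, termwise integration expresses $\sum_nc_n/(n+a)$ as the beta integral $\mathrm B(a,\frac12)$. We have
\begin{gather*}
\mathrm B\big(\tfrac14,\tfrac12\big)=\frac{\Gamma(\frac14)^2}{\sqrt{2\pi}}<5.245
\qquad\text{and}\qquad
\mathrm B\big(\tfrac54,\tfrac12\big)=\tfrac13\,\mathrm B\big(\tfrac14,\tfrac12\big),
\end{gather*}
where $\Gamma(\frac14)=3.62560\ldots$ is the value of the gamma function. Lemma~\ref{lem:pn} now yields
\begin{gather*}
J_0\le1+\tfrac5{12}\big(\mathrm B\big(\tfrac14,\tfrac12\big)-4\big)<1.519,\qquad
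J_1\le\tfrac5{12}\,\mathrm B\big(\tfrac54,\tfrac12\big)<0.729 .\qedhere
\end{gather*}
\end{proof}

\end{document}
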